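# On Fujita's very ampleness conjecture for semi-log canonical pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,\Delta)$ be a projective semi-log canonical pair of dimension $n$ whose local embedding dimensions are at most $N$, and let $L$ be an ample Cartier divisor. If $K_X+\Delta$ is Cartier, we prove that $j(K_X+\Delta+mL)$ is very ample for explicit $m=O(N\log n)$ and $j=O(\log N\log n)$. In particular, a stable variety of index one with hypersurface singularities is embedded by its $\ell$-th canonical system with $\ell=O(n\log^3n)$. We also obtain a spannedness theorem for reflexive sheaves on log terminal varieties.

## Introduction

We work over $\mathbb C$. The following problem is due to Fujita.

**Conjecture.** *Let $X$ be a smooth projective variety of dimension $n$ and $L$ an ample divisor. Then $|K_X+mL|$ is free for $m\ge n+1$ and very ample for $m\ge n+2$.*

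Kawamata [K] proved the freeness for $n=4$ by means of minimal centers of log canonical singularities. After the bounds of Angehrn–Siu [AS], Helmke [He], Ghidelli–Lacini [GL] and Han [Ha], the preprint [O] gave a proof in all dimensions.

Much less is known about very ampleness. Demailly [D], Ein–Lazarsfeld–Nakamaye [ELN] and Siu [Si] obtained bounds in which the coefficient of $K_X$ is larger than $1$. The usual way from freeness to very ampleness is Castelnuovo–Mumford regularity, which loses a factor of about $n$. For a manifold with ample canonical divisor, [O] therefore yields an embedding in degree $O(n^2)$, where the conjecture predicts $n+3$. For a stable variety of index one, [Li] and [F4, Lemma 7.1] yield $O(n^3)$. Stable surfaces are treated in [LR].

We replace the factor $n$ by logarithms. Throughout the paper:

* $(X,\Delta)$ is a projective semi-log canonical (slc) pair of dimension $n\ge1$, with $\Delta$ a $\mathbb Q$-divisor;
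* $N$ is an integer with $\dim\mathfrak m_x/\mathfrak m_x^2\le N$ for every closed point $x\in X$;
* $L$ is an ample Cartier divisor, and $H$ is a Cartier divisor such that $H-(K_X+\Delta)$ is nef;
* $A=H+mL$ for an integer $m>80N\log(2n+2)$;
* $\Lambda=\log(6N)$ and $\kappa=2\Lambda(1+\log n)$.

Our results are these.

(1) (Theorem 4.1): A Cartier divisor $M$ is very ample if $M-(K_X+\Delta)-2\kappa A$ is ample. There is a similar criterion for jets at several points.

(2) (Corollary 4.2): If $L-(K_X+\Delta)$ is nef, then $\ell L$ is very ample for all $\ell$ beyond a bound of order $N\log N\log^2n$. This applies to stable, Calabi–Yau and Fano pairs.

(3) (Theorem 4.3): If $(X,\Delta)$ is klt and $M$ is a $\mathbb Q$-Cartier Weil divisor with $M-(K_X+\Delta)-\kappa A$ ample, then $\mathcal O_X(M)$ is spanned. The index of $M$ plays no role. The spannedness of such sheaves was suggested in [K], following Smith [Sm].

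We may take $N=n+1$ for hypersurface singularities, and $N=2n$ for log canonical local complete intersections (by [EM]). In these cases (2) has Fujita's order of growth up to a factor $\log^3n$. We do not prove the very ampleness conjecture itself: the logarithms remain, and the coefficient of $K_X$ is not $1$.

The main point is Theorem 3.4. On every subvariety of dimension $d$, the divisor $A$ has a section of order at least $d/2\Lambda$ at any prescribed point. Where a center has small multiplicity, $L$ supplies this order. Where it has large multiplicity, its conductor is deep, and the canonical divisor supplies it.

The cutting of centers in §§1 and 2 is a variant of the method of [K]. The use of the canonical divisor against very singular subvarieties goes back to [D] and [ELN]. Multiplicities of centers were bounded by the embedding dimension in [He] and [Ha], and our numbers $b_i$ are related to the local discrepancy used there. Here the pair need not be log canonical at the point, nor the center normal. We deal with this in §3, and prove the main results in §4.

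## 1. Adjoint sheaves and their centers

Subvarieties are closed and irreducible. We use the Kawamata–Viehweg vanishing theorem in the following form ([KMM]).

**Theorem 1.1.** *Let $f:Y\to X$ be a morphism from a smooth projective variety, and $\Gamma$ a $\mathbb Q$-divisor on $Y$ whose fractional part has simple normal crossing (snc) support. If $\Gamma$ is ample, then $H^p(Y,K_Y+\lceil\Gamma\rceil)=0$ for $p>0$. If $\Gamma$ is $f$-ample, then $R^pf_*\mathcal O_Y(K_Y+\lceil\Gamma\rceil)=0$ for $p>0$.* □

**Definition 1.2.** A *model* is a triple $(Y,f,\Gamma)$ as in Theorem 1.1, with $Y$ irreducible and $\Gamma$ ample. Its *center* is $V=f(Y)$. The morphism $Y\to V$ need not be birational. For a $\mathbb Q$-divisor $\Gamma'$ on $Y$ we put
$$\Phi(\Gamma')=f_*\mathcal O_Y(K_Y+\lceil\Gamma'\rceil).$$
For an $\mathbb R$-Cartier divisor $T$ on $X$, we write $\Gamma>T$ if $\Gamma-f^*T$ is ample. Integral divisors are pulled back and restricted as line bundles when necessary.

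Suppose that finitely many divisors and ideals on $Y$ are given. Choose a log resolution $\mu:Y'\to Y$ of these and of the fractional part of $\Gamma$, together with an effective exceptional divisor $F$ such that $-F$ is $\mu$-ample. For small rational $\epsilon>0$, we call $(Y',f\mu,\mu^*\Gamma-\epsilon F)$ a *refinement*.

A refinement preserves $\Phi(\Gamma)$ and any finite set of inequalities $\Gamma>T$. If $\Gamma-\Theta$ has snc fractional part on $Y$, then $\Phi(\Gamma-\Theta)$ can only become smaller. We refine without comment, so that the ideals in use are invertible and all divisors in use together have snc support.

For a finite set $\Sigma$ of scheme points of $X$, let $\mathcal F_\Sigma$ be the semi-local stalk of a coherent sheaf $\mathcal F$. The functor $\mathcal F\mapsto\mathcal F_\Sigma$ is exact. A linear map on $\mathcal F_\Sigma$ is said to vanish on a subsheaf if it vanishes on its stalk.

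**Lemma 1.3.** *Let $(Y,f,\Gamma)$ be a model. Let $\Theta$ and $G$ be effective $\mathbb Q$-divisors, snc together with the fractional part of $\Gamma$, such that $\Gamma-\Theta$ is ample and $-G$ is $f$-nef. Let $\lambda$ be a nonzero $\mathbb C$-linear map on $\Phi(\Gamma)_\Sigma$ which vanishes on $\Phi(\Gamma-\Theta)$.*

*Then there exist a rational number $t\in(0,1]$, a component $S$ of $\Theta$, and ample $\mathbb Q$-divisors $\Gamma_\eta$ for small rational $\eta>0$, with the following properties. The coefficient of $S$ in $\Gamma_\eta$ is an integer, $\Gamma_\eta\to\Gamma-t\Theta$ as $\eta\to0$, and:*

(1) *$\Phi(\Gamma_\eta+S)\subset\Phi(\Gamma)$, and $\lambda$ vanishes on $\Phi(\Gamma_\eta)$ but not on $\Phi(\Gamma_\eta+S)$.*

(2) *With $\Gamma_S=\Gamma_\eta|_S$, the triple $(S,f|_S,\Gamma_S)$ is a model. The sequence*
$$0\to\Phi(\Gamma_\eta)\to\Phi(\Gamma_\eta+S)\to\Phi(\Gamma_S)\to0$$
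*is exact, and so is the sequence of its global sections.*

(3) *If $S\not\subset\operatorname{Supp}G$ and $u\ge0$ is rational, then $\Phi(\Gamma_S-uG|_S)$ is the image of $\Phi(\Gamma_\eta+S-uG)$. The latter is contained in $\Phi(\Gamma-(t-\eta)\Theta-uG)$.*

*Proof.* The divisor $\lceil\Gamma-t\Theta\rceil$ is a right continuous step function of $t$. Hence there is a least $t\in(0,1]$ such that $\lambda$ vanishes on $\Phi(\Gamma-t\Theta)$.

Let $S_1,\dots,S_p$ be the components of $\Theta$ along which $\Gamma-t\Theta$ has integral coefficient, and let $\theta_j$ be their coefficients in $\Theta$. Put
$$\Gamma^j=\Gamma-t\Theta+\eta(\theta_1S_1+\dots+\theta_jS_j).$$
For small $\eta$ these divisors are ample, and
$$\lceil\Gamma^j\rceil=\lceil\Gamma^{j-1}\rceil+S_j,\qquad \lceil\Gamma^p\rceil=\lceil\Gamma-(t-\eta)\Theta\rceil .$$
Let $j\ge1$ be the first index such that $\lambda$ does not vanish on $\Phi(\Gamma^j)$. It is independent of $\eta$. Set $S=S_j$ and $\Gamma_\eta=\Gamma^{j-1}$. Then (1) holds.

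By the snc condition, rounding up commutes with restriction to $S$. So (2) follows from the residue sequence of $S$ and Theorem 1.1. The first part of (3) follows in the same way, since $\Gamma_\eta-uG$ is $f$-ample. For the second part,
$$\lceil\Gamma_\eta+S-uG\rceil=\lceil\Gamma^j-uG\rceil\le\lceil\Gamma-(t-\eta)\Theta-uG\rceil.\qquad\square$$

The *strata* of $(X,\Delta)$ are the irreducible components of $X$ and its slc centers. They are finite in number. For a stratum $V$, let $V^-$ be the union of the strata properly contained in $V$. All unions carry the reduced structure. The following theorem collects what we need about slc pairs.

**Theorem 1.4** (Ambro, Fujino, Fujino–Liu).

(1) *An intersection of strata is a union of strata, and a union $X'$ of strata is seminormal. If $M$ is Cartier and $M-(K_X+\Delta)$ is ample, then $H^1(X,\mathcal I_{X'}(M))=0$.*

(2) *For a stratum $V$ there exist a smooth projective variety $Y$, a birational morphism $f:Y\to V$, an $\mathbb R$-divisor $B$ with snc support, and a nef $\mathbb R$-divisor $P$ such that*
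$$K_Y+B+P\equiv f^*(K_X+\Delta),\qquad f_*\mathcal O_Y(\lceil-B\rceil)=\mathcal I_{V^-}\subset\mathcal O_V .$$

*Proof.* By [F1, Theorem 1.2], the pair is quasi-log canonical with the same strata. Thus (1) is contained in [F2, Chapter 6].

By adjunction and [FL, Theorem 1.1], the normalization $\nu:Z\to V$ is quasi-log canonical, and $\nu_*\mathcal I_{\operatorname{Nqklt}Z}=\mathcal I_{V^-}$. By [F3, Theorem 1.7], there is a resolution $p:Y\to Z$ carrying $B$ and $P$ as in the first formula. Moreover, the coefficients of $B$ are at most $1$, its negative part is $p$-exceptional, and $p(B^{=1})=\operatorname{Nqklt}Z$. These conditions give $p_*\mathcal O_Y(\lceil-B\rceil)=\mathcal I_{\operatorname{Nqklt}Z}$. □

**Corollary 1.5.** *Let $V$ be a stratum, $M$ a Cartier divisor, and $T$ a nef $\mathbb R$-Cartier divisor with $M-(K_X+\Delta)-T$ ample. Then there is a model with center $V$ such that*
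$$\Gamma=f^*M-K_Y-B>T,\qquad f_*\mathcal O_Y(\lceil-B\rceil)=\mathcal I_{V^-},$$
*where $B$ is a $\mathbb Q$-divisor with snc support.*

*Proof.* In Theorem 1.4 (2), the divisor $f^*(M-T)-K_Y-B$ is nef and big. Pass to a higher resolution and use Kodaira's lemma. This divisor becomes ample after we add an arbitrarily small effective divisor to $B$, keeping snc support. A further small increase makes the coefficients of $B$ rational. Neither operation changes $\lceil-B\rceil$. □

## 2. General method

Let $x$ be a closed point of a subvariety $V$ of positive dimension, and let $\alpha=p/q$ be a positive rational number. A local section $g$ of a line bundle on $V$ has *order at least $\alpha$* at $x$ if $g^q$ is integral over $\mathfrak m_x^p\mathcal O_V$. Equivalently, $\operatorname{div}g$ is at least $\alpha$ times the exceptional divisor on the normalized blow-up of $x$. This property is inherited by subvarieties through $x$.

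**Proposition 2.1.** *Let $0<\alpha_1\le\dots\le\alpha_n$ be rational numbers. Assume that for every subvariety $V$ of dimension $d\ge1$ and every closed point $x\in V$, there is a nonzero section of $A|_V$ of order at least $\alpha_d$ at $x$.*

*Let $\Sigma$ be a set of $r$ closed points with ideal $\mathfrak n$, and let $s\ge0$ be an integer. If a model satisfies*
$$\Gamma>r\Big(\frac s{\alpha_1}+\sum_{d=1}^n\frac1{\alpha_d}\Big)A,$$
*then $H^0(X,\Phi(\Gamma))\to\Phi(\Gamma)/\mathfrak n^{s+1}\Phi(\Gamma)$ is surjective.*

*Proof.* The assumption for curves shows that $A$ is nef. Let $\lambda$ be a nonzero linear form on $\Phi(\Gamma)/\mathfrak n^{s+1}\Phi(\Gamma)$. We must find a global section on which $\lambda$ is nonzero. This is obvious if the center $V$ is a point. Otherwise put $d=\dim V$ and $\mathfrak n\mathcal O_Y=\mathcal O_Y(-G)$.

*Step 1.* We show that $\lambda$ vanishes on $\Phi(\Gamma-(d+s)G)$.

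Near a point of $\Sigma\cap V$, the ideal $\mathfrak n\mathcal O_V$ has a reduction with $d$ generators. They generate $\mathcal O_Y(-G)$, so their Koszul complex is exact. Tensor it with $\mathcal O_Y(K_Y+\lceil\Gamma\rceil-jG)$ for an integer $j\ge d$. By Theorem 1.1, no term has higher direct images. Hence
$$\Phi(\Gamma-jG)\subset\mathfrak n\,\Phi(\Gamma-(j-1)G).$$
This is the usual proof of Skoda's theorem. Applying it for $j=d,\dots,d+s$ gives the claim.

*Step 2.* For $0\le u\le n+s$, define
$$c(u)=r\int_0^u\frac{dw}{\alpha_{\delta(w)}},\qquad\delta(w)=\max\{1,\lceil w-s\rceil\}.$$
The coefficient in the statement is $c(n+s)$. By Step 1, it suffices to prove the following assertion.

> If $0<u\le d+s$ is rational, $\lambda$ vanishes on $\Phi(\Gamma-uG)$, and $\Gamma>c(u)A$, then $\lambda$ is nonzero on a global section.

We use induction on $\dim Y$. For each $x\in\Sigma\cap V$, choose a nonzero section $\sigma_x$ of $A|_V$ of order at least $\alpha_d$ at $x$. Put
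$$\Theta=\frac u{\alpha_d}\sum_xf^*\operatorname{div}\sigma_x .$$
Then $\Theta\ge uG$, so $\lambda$ vanishes on $\Phi(\Gamma-\Theta)$.

For $w\le u$ we have $\delta(w)\le d$. Hence $c(u)-c((1-t)u)\ge rtu/\alpha_d$, and
$$\Gamma-t\Theta>c((1-t)u)A\qquad(0\le t\le1).\tag{a}$$
Thus Lemma 1.3 applies. The form $\lambda$ induces a nonzero form $\lambda_S$ on $\Phi(\Gamma_S)/\mathfrak n^{s+1}\Phi(\Gamma_S)$. Since global sections lift, it is enough to treat $\lambda_S$. We are done if $f(S)$ is a point.

Otherwise $S\not\subset\operatorname{Supp}G$. By Lemma 1.3 (3) and $\Theta\ge uG$, the form $\lambda_S$ vanishes on $\Phi(\Gamma_S-u'G|_S)$, where $u'=(1-t+\eta)u$. By (a), we have $\Gamma_S>c(u')A$ for small $\eta$. Step 1 allows us to replace $u'$ by $\min\{u',\dim f(S)+s\}$. The induction hypothesis now applies. □

## 3. Conductors of centers

We call a model an *ideal model* if $\Gamma=f^*A-K_Y-B$ for a $\mathbb Q$-divisor $B$ with snc support, and
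$$\mathfrak f=f_*\mathcal O_Y(\lceil-B\rceil)$$
is a nonzero ideal of $\mathcal O_V$. Here both sheaves are regarded as sheaves of rational functions on $Y$.

Then $\Phi(\Gamma)=\mathfrak f\otimes\mathcal O(A)$. Since $f$ factors through the normalization of $V$, the ideal $\mathfrak f$ lies in the conductor. In a refinement, $B$ is replaced by its crepant pull-back plus $\epsilon F$.

Fix an ideal model with $d=\dim V\ge1$ and a closed point $x\in V$. Write $\mathfrak m=\mathfrak m_x\mathcal O_V$ and $\mathfrak m\mathcal O_Y=\mathcal O_Y(-G)$. Then $f$ factors as
$$Y\xrightarrow{\,h\,}\tilde V\xrightarrow{\,\pi\,}V,$$
where $\pi$ is the normalized blow-up of $\mathfrak m$. Let $E=\sum r_iE_i$ be the divisor of $\mathfrak m$ on $\tilde V$, and put $v_i=\operatorname{ord}_{E_i}/r_i$.

For rational $u\ge0$ we define
$$\mathfrak f_u=f_*\mathcal O_Y(\lceil-B-uG\rceil)\subset\mathfrak f,\qquad
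b_i=\max_Q\frac{\operatorname{coef}_QB-1}{\operatorname{coef}_QG},$$
where $Q$ runs over the prime divisors of $Y$ with $h(Q)=E_i$. The numbers $b_i$ do not decrease in a refinement.

**Lemma 3.1.**

(1) *We have $v_i(\mathfrak f_u)>u+b_i$. If $u\ge d-1$, then $v_i(\mathfrak f_u)$ is the least element of $\frac1{r_i}\mathbb Z$ with this property. In particular, $b_i\ge-d$.*

(2) *Let $R$ be a positive integer. In $\mathcal O=\mathcal O_{V,x}$, put $I=\mathfrak m^R$ and $J=I+\mathfrak f_{d-1}$. Then the Hilbert–Samuel multiplicities satisfy*
$$e(I)-e(J)\le d\,R^{d-1}\operatorname{length}(\mathcal O/\mathfrak m^R),$$
*where $e(\mathcal O)=0$.*

*Proof.* (1) Put $\mathcal G_u=h_*\mathcal O_Y(\lceil-B-uG\rceil)$. Then $\pi_*\mathcal G_u=\mathfrak f_u$ and $\mathcal G_{u+1}=\mathcal G_u(-E)$.

The generic stalk of $\mathcal G_u$ is that of $\mathfrak f$, namely $\mathbb C(V)$. In particular, the components of $B$ which dominate $V$ impose no condition on $g\in\mathbb C(V)$. For $Q$ as above, $\operatorname{ord}_Qg=v_i(g)\operatorname{coef}_QG$. So the stalk of $\mathcal G_u$ at the generic point of $E_i$ is
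$$\{g\in\mathbb C(V)\,;\,v_i(g)>u+b_i\}.$$
This gives the first assertion.

Theorem 1.1, applied to $h$ and to $f$, gives $R^p\pi_*\mathcal G_u=0$ for $p>0$ and $u\ge0$. The sheaf $\mathcal O(-E)$ is $\pi$-ample and $\pi$-generated, and the fibers of $\pi$ have dimension at most $d-1$. By relative Castelnuovo–Mumford regularity, $\mathcal G_u$ is $\pi$-generated for $u\ge d-1$. This gives the second assertion. Finally,
$$0\le v_i(\mathfrak f_{d-1})\le d+b_i .$$

(2) Put $\deg E_i=(E_i\cdot(-E)^{d-1})$ and $w_i=v_i(\mathfrak f_{d-1})$. We first show that
$$\sum_ir_i\deg E_i\cdot\max\{R-w_i,0\}\le\operatorname{length}(\mathcal O/\mathfrak m^R).\tag{b}$$

Work over an affine neighborhood of $x$. Take $d-1$ general linear combinations of generators of $\mathfrak m$. As sections of $\mathcal O(-E)$, they cut out a curve $C\subset\tilde V$, and they form a regular sequence for the sheaves $\mathcal G_j$. The Koszul resolution of $\mathcal G_{d-1}|_C$ consists of sums of $\mathcal G_0,\dots,\mathcal G_{d-1}$, which have no higher direct images. Hence
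$$\mathfrak f_{d-1}\to\pi_*(\mathcal G_{d-1}|_C)$$
is surjective.

By Bertini's theorem, $C$ meets $E_i$ transversally at $\deg E_i$ general points. At each of them, $C$ is smooth with a local parameter $z$, and $\mathcal G_{d-1}|_C=(z^{r_iw_i})$. Moreover, $C$ is finite over a neighborhood of $x$. So restriction of functions maps $\mathfrak f_{d-1}$ onto the direct sum of the modules $(z^{r_iw_i})/(z^{r_iR})$, taken over the points with $w_i<R$. This map kills $\mathfrak f_{d-1}\cap\mathfrak m^R$, and (b) follows.

Let $e_j$ be the mixed multiplicity of $j$ copies of $J$ and $d-j$ copies of $I$. Computing intersection numbers on $\tilde V$, we have
$$e_0=R^d\sum_ir_i\deg E_i,\qquad e_1=R^{d-1}\sum_ir_i\deg E_i\cdot\min\{R,w_i\}.$$
Thus (b) says that $e_0-e_1\le R^{d-1}\operatorname{length}(\mathcal O/\mathfrak m^R)$.

If $J=\mathcal O$, then $e_1=0$ and we are done. Otherwise the inequalities $e_j^2\le e_{j-1}e_{j+1}$ of Teissier and Rees–Sharp [RS] give
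$$e(J)=e_d\ge e_0(e_1/e_0)^d\ge e_0-d(e_0-e_1).\qquad\square$$

The next proposition raises all the $b_i$ at a cost which does not depend on the multiplicity of $V$.

**Proposition 3.2.** *Let $a$ be an integer with $1\le a\le1+d/\Lambda$. Then there is an effective $\mathbb Q$-Cartier divisor $D\sim_{\mathbb Q}40NL|_V$ such that $v_i(D)\ge a-b_i$ for all $i$.*

*Proof.* Apply Lemma 3.1 (2) with $R=d+a$. We have $d\le N$ and $\Lambda\ge\log6$. Also
$$d\le R-1\le d(1+1/\Lambda),\qquad(dR^{d-1})^{1/d}\le R\le2.56\,d .$$
The standard estimate for binomial coefficients gives
$$\operatorname{length}(\mathcal O/\mathfrak m^R)\le\binom{N+R-1}{R-1}\le\Big(2.72\Big(1+\frac Nd\Big)\Big)^{R-1}\le\Big(\frac{5.44N}d\Big)^{d(1+1/\Lambda)}.$$
Since $(6N)^{1/\Lambda}<2.72$, the last term is at most $(14.8N/d)^d$. Therefore
$$e(I)-e(J)<(40N)^d\le(40N)^d(L^d\cdot V).$$

Choose a general $g\in(\mathfrak f_{d-1})_x$, so that $v_i(g)\le d+b_i$ for all $i$. Trivialize $L$ at $x$ and consider the linear map
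$$H^0(V,40NqL)\to J^q/I^q,\qquad\sigma\mapsto\sigma g^q .$$
The target has dimension $(e(I)-e(J))q^d/d!+O(q^{d-1})$. So for large $q$ the kernel contains some $\sigma\ne0$. Then
$$v_i(\sigma)\ge q(R-v_i(g))\ge q(a-b_i),$$
and we put $D=\frac1q\operatorname{div}\sigma$. □

**Proposition 3.3.** *Let $(Y,f,\Gamma)$ be an ideal model, $W\subset V$ a subvariety on which $\mathfrak f$ does not vanish identically, and $x\in W$ a closed point. Let $a$ be an integer with $1\le a\le1+(\dim W)/\Lambda$. Assume that*
$$\Gamma>\big(\gamma+40N\log(2n+2)\big)L$$
*for some $\gamma\ge0$. Then there is an ideal model $(Y',f',\Gamma')$, with center $V'$ and ideal $\mathfrak f'$, such that:*

(1) *$W\subset V'\subset V$, and $\mathfrak f'$ does not vanish identically on $W$;*

(2) *$\Gamma'>\gamma L$, and every global section of $\mathfrak f'\otimes\mathcal O(A)$ is the restriction of one of $\mathfrak f\otimes\mathcal O(A)$;*

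(3) *either $V'=\{x\}$, or all elements of $\mathfrak f'_x$ have order at least $a/2$ at $x$.*

*Proof.* *Step 0.* We may assume that $V\ne\{x\}$. We prove the conclusion by induction on $\dim Y$, under the following hypothesis: there is a rational number $w\ge a/2$ such that
$$b_i\ge a-w\ \text{ for all }i,\qquad\Gamma>\big(\gamma+40N\log(2w/a)\big)L.\tag{c}$$
At the outset (c) holds with $w=a+n$, by Lemma 3.1 (1).

If $w=a/2$, the given model will do. Otherwise put $\theta=1-a/(2w)$. Take $D$ as in Proposition 3.2 and set $\Theta=\theta f^*D$.

Let $0\le t\le1$. If $B$ is replaced by $B+t\Theta$, then $b_i$ becomes
$$b_i+t\theta v_i(D)\ge a-(1-t\theta)w.\tag{d}$$
Since $\log(1-t\theta)\le-t\theta$, we also have
$$\Gamma-t\Theta>\big(\gamma+40N\log(2(1-t\theta)w/a)\big)L.\tag{e}$$
Note that $(1-t\theta)w\ge a/2$, with equality for $t=1$.

*Step 1.* Suppose that $f_*\mathcal O_Y(\lceil-B-\Theta\rceil)$ does not vanish identically on $W$. Then $(Y,f,\Gamma-\Theta)$ is the required model, by (d), (e) and Lemma 3.1 (1).

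*Step 2.* In the other case we apply Lemma 1.3. We take for $\Sigma$ the generic point of $W$, and for $\lambda$ the restriction to $W$. Write $\Gamma_\eta=f^*A-K_Y-B_\eta$.

Near the generic point of $W$, the function $1$ belongs to the ideal
$$\mathfrak f^+=f_*\mathcal O_Y(\lceil-B_\eta\rceil+S)\subset\mathfrak f$$
but not to $f_*\mathcal O_Y(\lceil-B_\eta\rceil)$. Hence $W\subset f(S)$, and the coefficient of $S$ in $B_\eta$ is $1$.

Put $B_S=(B_\eta-S)|_S$. The surjection of Lemma 1.3 (2) is then the restriction of functions to $S$, and
$$f_*\mathcal O_S(\lceil-B_S\rceil)=\mathfrak f^+\mathcal O_{f(S)}.$$
So $(S,f|_S,\Gamma_S)$ is an ideal model, and it satisfies (1) and (2) for small $\eta$. We are done if $f(S)=\{x\}$.

*Step 3.* Suppose that $f(S)\ne\{x\}$. We mark the objects of the new model by a prime, and put $w'=(1-(t-\eta)\theta)w$.

By Lemma 1.3 (3), (d) and Lemma 3.1 (1), every element of $\mathfrak f'_u$ is the restriction of a function on $V$ of order at least $u+a-w'$, for all large rational $u$. Orders are inherited by subvarieties, so
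$$v'_j(\mathfrak f'_u)\ge u+a-w'.$$
Choose a large $u$ such that $u+b'_j$ is slightly less than an integer. By Lemma 3.1 (1), the left hand side is equal to that integer. In the limit we obtain $b'_j\ge a-w'$.

By (e), the second inequality of (c) holds for $\Gamma_S$ and $w'$ if $\eta$ is small. The induction hypothesis finishes the proof. □

**Theorem 3.4.** *Let $W\subset X$ be a subvariety of dimension $d\ge1$, and $x\in W$ a closed point. Then $A|_W$ has a nonzero section of order at least*
$$\alpha_d=\tfrac12\big(1+\lfloor d/\Lambda\rfloor\big)$$
*at $x$.*

*Proof.* Let $V$ be a stratum which is minimal among those containing $W$. Then $W\not\subset V^-$. Put $\gamma=40N\log(2n+2)$. The divisor $A-(K_X+\Delta)-2\gamma L$ is ample. So Corollary 1.5 gives an ideal model with $\mathfrak f=\mathcal I_{V^-}$ and $\Gamma>2\gamma L$.

Apply Proposition 3.3 with $a=2\alpha_d$. Since $\dim W\ge1$, we obtain an ideal model with $\Gamma'>\gamma L$ whose ideal $\mathfrak f'$ has order at least $\alpha_d$ at $x$. This ideal does not vanish at some closed point $y\in W$.

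Apply Proposition 3.3 once more, to this model, the subvariety $\{y\}$ and $a=1$. The resulting ideal does not vanish at $y$, so it cannot have positive order there. Hence the new center is $\{y\}$. By (2) of that proposition, $\mathfrak f'\otimes\mathcal O(A)$ has a global section which is nonzero at $y$. Its restriction to $W$ is the required section. □

## 4. Very ampleness

By Theorem 3.4, the divisor $A$ is nef and satisfies the assumption of Proposition 2.1. Since $\alpha_1=\frac12$ and $\alpha_d\ge d/2\Lambda$, we have
$$\frac s{\alpha_1}+\sum_{d=1}^n\frac1{\alpha_d}\le2s+\kappa.\tag{f}$$

**Theorem 4.1.** *Let $M$ be a Cartier divisor on $X$, and let $r\ge1$ and $s\ge0$ be integers. If*
$$M-(K_X+\Delta)-r(\kappa+2s)A$$
*is ample, then $|M|$ generates $s$-jets simultaneously at any $r$ distinct points of $X$. In particular, $M$ is very ample if $M-(K_X+\Delta)-2\kappa A$ is ample.*

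*Proof.* Let $\mathfrak n$ be the ideal of the $r$ points, and $\lambda$ a nonzero linear form on $\mathcal O_X(M)/\mathfrak n^{s+1}\mathcal O_X(M)$. We look for a global section on which $\lambda$ is nonzero.

*Step 1.* Let $X'$ be minimal among the unions of strata such that $\lambda$ vanishes on $\mathcal I_{X'}(M)$. The whole of $X$ is such a union, and $X'$ is not empty. Let $V$ be an irreducible component of $X'$, and $X''$ the union of all the other strata contained in $X'$. By minimality, $\lambda$ induces a nonzero form on $(\mathcal I_{X''}/\mathcal I_{X'})(M)$.

By Theorem 1.4 (1), we have $V\cap X''=V^-$ as sets, and $X'$ is seminormal. So a local function on $V$ which vanishes on $V^-$ extends by zero to a regular function on $X'$. Hence
$$\mathcal I_{X''}/\mathcal I_{X'}\cong\mathcal I_{V^-}\subset\mathcal O_V .$$

*Step 2.* By Corollary 1.5, there is a model with $\Phi(\Gamma)=\mathcal I_{V^-}(M)$ and $\Gamma>r(\kappa+2s)A$. By Proposition 2.1 and (f), the form $\lambda$ is nonzero on a global section of this sheaf. That section lifts to $\mathcal I_{X''}(M)$, because $H^1(X,\mathcal I_{X'}(M))=0$. This proves the first assertion.

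For the second, take $(r,s)=(2,0)$ and $(1,1)$, and note that $\kappa+2\le2\kappa$. □

**Corollary 4.2.**

(1) *The divisor $jA$ is very ample for every integer $j\ge4\log(6N)(1+\log n)+1$. If $K_X+\Delta$ is Cartier, this applies to $A=K_X+\Delta+mL$.*

(2) *Let $\tau\ge0$ be an integer such that $\tau L-(K_X+\Delta)$ is nef. Then $\ell L$ is very ample for every integer*
$$\ell>\tau+4\log(6N)(1+\log n)\big(\tau+1+80N\log(2n+2)\big).$$
*For a stable pair, we may take $\tau=1$ and any Cartier positive multiple of $K_X+\Delta$ for $L$. If $-(K_X+\Delta)$ is nef, we may take $\tau=0$ and any $L$.*

*Proof.* (1) follows from Theorem 4.1, since $A$ is nef and $A-(K_X+\Delta)$ is ample. For (2), take $H=\tau L$ and the least admissible $m$. □

**Theorem 4.3.** *Assume that $(X,\Delta)$ is klt. Let $M$ be a $\mathbb Q$-Cartier Weil divisor such that $M-(K_X+\Delta)-\kappa A$ is ample. Then the reflexive sheaf $\mathcal O_X(M)$ is generated by global sections.*

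*Proof.* We may assume that $X$ is irreducible. Let $f:Y\to X$ be a log resolution, and write $K_Y+B=f^*(K_X+\Delta)$. The coefficients of $B$ are less than $1$, so $\lceil f^*M-B\rceil\ge\lfloor f^*M\rfloor$. Both divisors push forward to $M$. Hence
$$f_*\mathcal O_Y(\lceil f^*M-B\rceil)=\mathcal O_X(M).$$
As in Corollary 1.5, a small perturbation of $f^*(M-K_X-\Delta)$ gives a model with $\Phi(\Gamma)=\mathcal O_X(M)$ and $\Gamma>\kappa A$. Apply Proposition 2.1 with $(r,s)=(1,0)$, and then Nakayama's lemma. □
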